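# Rigidity of the surface temperature and uniformly distributed measures of codimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spread heat uniformly over a hypersurface of $\mathbb R^{n+1}$ and let it diffuse. Can the hypersurface be isothermal at every later time? This happens exactly when its area measure is *uniformly distributed*, meaning that the mass of a ball centered on the support depends only on the radius. Kowalski and Preiss classified these measures when that mass equals the area of a flat disc.

We remove this assumption and classify all uniformly distributed measures of codimension one, in every dimension, with no hypothesis of smoothness, connectedness or growth. The supports are the homogeneous ones, the light cone of $\mathbb R^4$, and two infinite systems of concentric spheres in $\mathbb R^3$, the last three possibly multiplied by a Euclidean factor. The proof compares the two sides of the support, following in one step an idea of Bisterzo and Savo.

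## 1. Introduction

### 1.1. The surface temperature and the main result

Let $\mu$ be a nonzero Radon measure of polynomial growth on $\mathbb R^{n+1}$, $n\ge1$, with support $\Sigma$. Its *temperature* is the solution of the heat equation with initial datum $\mu$:
$$u(t,x)=(4\pi t)^{-\frac{n+1}2}\int e^{-|x-z|^2/4t}\,d\mu(z).$$
We study the overdetermined condition
$$u(t,x)=c(t)\qquad\text{for all }t>0,\ x\in\Sigma. \tag{1.1}$$
By injectivity of the Laplace transform, (1.1) is equivalent to the following property, which goes back to Christensen [Ch].

**Definition 1.1.** A nonzero Radon measure $\mu$ is *uniformly distributed* if there is a function $f$ such that $\mu(B_r(x))=f(r)$ for all $x\in\Sigma$ and $r>0$. It has *codimension one* if $\Sigma$ has Hausdorff dimension $n$.

The obvious examples are invariant measures on orbits of closed groups of isometries. The classification of uniformly distributed measures is a long-standing problem; see [KiP, LP]. We solve it in codimension one.

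**Theorem A.** *A measure $\mu$ on $\mathbb R^{n+1}$ is uniformly distributed of codimension one if and only if it is a positive multiple of $\mathcal H^n|_\Sigma$, where $\Sigma$ is, up to a similarity, one of the following:*

1. *$X\times\mathbb R^n$, where $X=\{0\}$, $X=\{0,1\}$, or $X=\{0,b\}+\mathbb Z$ with $0\le b<\frac12$;*
2. *$\mathbb S^k\times\mathbb R^{n-k}$, with $1\le k\le n$;*
3. *$\{x\in\mathbb R^4:x_4^2=x_1^2+x_2^2+x_3^2\}\times\mathbb R^{n-3}$, with $n\ge3$;*
4. *$\{x\in\mathbb R^3:|x|\in\mathcal R\}\times\mathbb R^{n-2}$, with $n\ge2$, where $\mathcal R=\{1,2,3,\dots\}$ or $\mathcal R=\{\frac12,\frac32,\frac52,\dots\}$.*

In particular, a smooth connected support is a hyperplane, a sphere or a spherical cylinder. In the plane, every uniformly distributed measure of dimension one is homogeneous.

The sets in (3) and (4) are not homogeneous. The cone is due to Preiss [Pr]. The examples in (4) follow from Archimedes' theorem on spherical zones, and we claim no priority for them. Our contribution is that the list is complete.

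### 1.2. Uniform measures and the theorem of Kowalski and Preiss

When $f(r)$ is a multiple of $r^m$, the measure is called *$m$-uniform*. Such measures are central to Preiss' rectifiability theorem [Pr]. The closest earlier result is the following, where $\omega_n$ is the volume of the unit $n$-ball.

**Theorem 1.2** ([KoP]). *A nonzero measure on $\mathbb R^{n+1}$ is uniformly distributed with $f(r)=\omega_nr^n$ if and only if it is the area measure of a hyperplane or of a cone congruent to (3).*

Codimension one is sometimes quoted as settled on the strength of [KoP]. To our knowledge, however, the earlier classifications in arbitrary dimension prescribe $f(r)=\omega_nr^n$, at least for small $r$. That excludes even the sphere $\mathbb S^3$.

The hypothesis of Theorem 1.2 matters because, through Preiss' expansion of Gaussian moments, it places $\Sigma$ in a quadric. If $f$ grows like $r^{n+1}$, this conclusion fails, as (1) and (4) show. A priori $\Sigma$ could then be, say, a triply periodic surface. Most of the paper deals with this case.

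### 1.3. The strategy of proof; the two heat flows and the mirror condition

Bisterzo and Savo [BS] study domains whose boundary stays at temperature $\frac12$. They observe that the temperature then solves a Dirichlet problem on each side of the boundary, so that the two heat flows can be compared term by term. Curvature enters the two expansions with opposite signs, and rigidity follows. We use this idea in the first of our two comparisons.

First, under (1.1) the flows into the two sides of $\Sigma$ have a constant sum, and their difference is measured by $\nabla u$. Where they agree, $\Sigma$ is flat (Theorem 4.1). Hence the curved part of $\Sigma$ is, on a dense set, a regular level set of $u$. This lets us pass curvature to the limit under translations, although we have no curvature bound.

Second, we compare what reaches a point $x\in\Sigma$ from *distant* points of $\Sigma$ on its two sides. Suppose that a line normal to $\Sigma$ at $y$ crosses $\Sigma$ obliquely at $x$. The contribution of $y$ must then be cancelled by that of its mirror image in the tangent hyperplane at $x$. These contributions are exponentially small for the heat kernel, so we detect them with an oscillating radial kernel. The outcome is an identity between two determinants, which we call the *mirror condition*.

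Applied to very long oblique segments, the mirror condition yields a union of parallel hyperplanes with the same function $f$. Once $f$ is known, the same condition applied to orthogonal segments determines $\Sigma$.

### 1.4. Related results

Kirchheim and Preiss [KiP] proved that the support is always an analytic variety. They also treated measures on the line and bounded supports in the plane. Laurain and Petrache [LP] classified connected one-dimensional supports, and Nimer [Ni] described conical $3$-uniform measures.

For the characteristic function of a domain in place of $\mu$, see [MPS, MPSS, CSU, BS]. The authors of [MPSS] anticipate that a classification in general dimension should use balls of all radii, as ours does.

Three further ingredients have known sources. Section 4 adapts Savo's proof that constant heat flow forces constant principal curvatures [Sa], using a resolvent expansion of the kind found in [CSU]. Cancellation between mirror points is familiar from the microlocal study of spherical means [AQ]; here we also need its amplitude. Appendix A is a version of Preiss' moment argument.

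### 1.5. Scheme of the paper

Section 2 collects preparatory results and Section 3 verifies the examples. Section 4 compares the two heat flows. We derive the mirror condition in Section 5 and exploit it in Section 6. Section 7 concludes the proof. The appendices prove two statements from Section 2.

## 2. Main preparatory theorems

**Theorem 2.1** ([KiP]). *Let $\mu$ be uniformly distributed in $\mathbb R^{n+1}$. Then*
$$\mu(B_R(z))\le C_n(R/r)^{n+1}f(r)\qquad(z\in\mathbb R^{n+1},\ 0<r\le R), \tag{2.1}$$
*and $\Sigma$ is the zero set of a real analytic function on $\mathbb R^{n+1}$. For some integer $m$, the measure $\mu$ is a multiple of $\mathcal H^m|_\Sigma$, and $\Sigma$ is an $m$-dimensional analytic submanifold outside a closed $\mathcal H^m$-null set.*

From now on $m=n$ and $\mu=\mathcal H^n|_\Sigma$. We write $\Sigma_{\rm reg}$ for the set of points near which $\Sigma$ is an analytic hypersurface. Theorem 2.1 has three immediate consequences.

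- **(P1)** $\Sigma_{\rm reg}$ is dense in $\Sigma$, $f(r)\sim\omega_nr^n$ as $r\to0$, and $\mu(B_r(z))\le C(r^n+r^{n+1})$.
- **(P2)** If an analytic map from a connected manifold sends a nonempty open set into $\Sigma$, then its whole image lies in $\Sigma$.
- **(P3)** $\Sigma$ contains no two pieces of hypersurface crossing transversally, since the density at a crossing would be at least $2$.

Let $\mathcal C_f$ be the class of supports of all uniformly distributed measures with the given function $f$. Since $f(r)\sim\omega_nr^n$, each of these measures is the restriction of $\mathcal H^n$ to its support.

**Lemma 2.2.** *Let $\Sigma\in\mathcal C_f$, and let $\operatorname{dist}(z_j,\Sigma)$ be bounded. Along a subsequence, $\Sigma_j=\Sigma-z_j$ converges locally in the Hausdorff sense to some $\Sigma'\in\mathcal C_f$. For each $t>0$ the temperatures converge in $C^\infty_{\rm loc}$.*

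*Proof.* By (P1), a subsequence of the translated measures has a weak limit $\mu'$, and the temperatures converge with all derivatives. Since $f>0$, the supports converge and $\mu'\neq0$. If $x_j\in\Sigma_j$ tends to $x$ and $\psi\in C_c([0,\infty))$, then
$$\int\psi(|x-z|)\,d\mu'=\lim_j\int\psi(|x_j-z|)\,d\mu_j=\int\psi\,df.\qquad\square$$

A *quadric* is the zero set of a nonzero polynomial of degree at most two. A set is *relatively dense* if it meets every ball of some fixed radius. The following is proved in Appendix A.

**Theorem B.** *Either every member of $\mathcal C_f$ lies in a quadric, or every member of $\mathcal C_f$ is relatively dense.*

For a hypersurface with unit normal $N$ we put $S=-\nabla N$. We use three classical local facts; see [CR].

- **(G1)** Where $S$ has constant rank $k$, the fibers of $N$ are open subsets of affine $(n-k)$-planes, tangent to $\ker S$.
- **(G2)** If a principal curvature $\kappa\ne0$ has constant multiplicity two, its eigenspaces are tangent to pieces of round $2$-spheres. Along each of these, $\kappa$ and $x+N/\kappa$ are constant.
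- **(G3)** A connected hypersurface with constant principal curvatures is part of a hyperplane, a sphere or a spherical cylinder.

Finally we need the expansion of the flow into one side of a smooth hypersurface $W$. Let $\Delta$ be the positive Laplacian, $\rho$ the distance to $W$ on the side into which $N$ points, and
$$\eta=\Delta\rho=\sum_i\frac{\kappa_i}{1-\rho\kappa_i}.$$
A prime denotes $\partial_\rho$, and $\bar\nabla,\bar\Delta$ act on the level sets of $\rho$. Define functions $w_k$, vanishing on $W$, by
$$w_0'=\frac\eta2,\qquad 2w_{k+1}'=w_k''-\eta w_k'-\bar\Delta w_k+\sum_{i+j=k}\big(w_i'w_j'+\langle\bar\nabla w_i,\bar\nabla w_j\rangle\big). \tag{2.2}$$

**Lemma 2.3.** *Let $V_\lambda$, $\lambda\ge1$, be uniformly bounded solutions of $(\Delta+\lambda^2)V_\lambda=0$ in a fixed one-sided neighborhood of $W$, with boundary value $1$ on $W$. Then, at each point of $W$,*
$$\frac{\partial V_\lambda}{\partial N}\sim-\lambda+\sum_{k\ge0}w_k'\,\lambda^{-k}\qquad\text{as }\lambda\to\infty.$$

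The proof is in Appendix B.

## 3. Sufficient conditions for uniform distribution

The sets (1) and (2) are homogeneous, and (3) is covered by Theorem 1.2. By Fubini's theorem, multiplication by a Euclidean factor preserves uniform distribution, and the new $f$ depends only on the old one. So it remains to treat (4) in $\mathbb R^3$.

Let $|x|=a>0$. On the sphere $|z|=R$, the area element is $\frac{\pi R}{a}\,d(|x-z|^2)$. The part of this sphere inside $B_r(x)$ therefore has area
$$\frac{\pi R}{a}\Big[\big(r^2-(R-a)^2\big)_+-\big(r^2-(R+a)^2\big)_+\Big].$$
Take $a\in\mathcal R$ and sum over $R\in\mathcal R$. The set $\mathcal R\cup(-\mathcal R)$ is $a+\mathbb Z$, except possibly for $0$, which has weight zero. The total is
$$\pi\sum_{j\in\mathbb Z}\frac{a+j}{a}(r^2-j^2)_+=\pi\sum_{j\in\mathbb Z}(r^2-j^2)_+ .$$
Thus the sets (4) are uniformly distributed, *with the same function $f$ as $\mathbb Z\times\mathbb R^n$*.

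## 4. Rigidity: the heat flows of the two sides

**Theorem 4.1.** *Let $W\subset\Sigma_{\rm reg}$ be open. If $\nabla u(t,x)=0$ for all $t>0$ and $x\in W$, then $S=0$ on $W$.*

*Proof.* We may assume that $W$ is connected and splits a small ball into two sides, with inner normals $N_\pm=\pm N$. Put
$$v_\lambda=\int_0^\infty e^{-\lambda^2t}u(t,\cdot)\,dt,\qquad\lambda\ge1.$$
By (P1), $u\le C(1+t^{-1/2})$, and $c(t)\ge C^{-1}t^{-1/2}$ for $t\le1$. Hence $v_\lambda\le C/\lambda$ everywhere, and on $\Sigma$ it equals a constant $c_\lambda\ge(C\lambda)^{-1}$. So Lemma 2.3 applies to $V_\lambda=v_\lambda/c_\lambda$ on both sides.

The function $v_\lambda$ is the single layer potential of $\Sigma$ for $\Delta+\lambda^2$, with density $1$. The classical jump relations give
$$\frac{\partial v_\lambda}{\partial N_\pm}=-\frac12\pm\int_0^\infty e^{-\lambda^2t}\frac{\partial u}{\partial N}\,dt=-\frac12\qquad\text{on }W.$$
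Consequently each $w_k'|_W$ is a constant, and it is the same constant for the two sides. Since $w_0'=\eta/2$ changes sign with $N$, the hypersurface $W$ is minimal.

We show by induction that $\partial_\rho^m\eta|_W$ is constant for every $m$. Let $m\geq1$ and assume this for all lower orders. Then, with $\psi=\partial_\rho^m\eta|_W$,
$$\eta=g(\rho)+\frac{\rho^m}{m!}\psi+O(\rho^{m+1}),$$
where $g$ depends on $\rho$ alone. We claim that
$$w_k'=g_k(\rho)+2^{-k-1}\frac{\rho^{m-k}}{(m-k)!}\psi+O(\rho^{m-k+1}),\qquad0\le k\le m.$$
This is clear for $k=0$. Suppose it holds up to some $k<m$. Then every term on the right of (2.2), except $w_k''$, is a function of $\rho$ modulo $O(\rho^{m-k})$. The term $w_k''$ gives the claim for $k+1$.

Taking $k=m$ and $\rho=0$ shows that $\psi=m!\operatorname{tr}S^{m+1}$ is constant. Thus $W$ has constant principal curvatures. Being minimal, it is flat by (G3). $\square$

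**Corollary 4.2.** *In Lemma 2.2, the convergence $\Sigma_j\to\Sigma'$ is smooth near each point of a dense open subset of $\{x\in\Sigma'_{\rm reg}:S(x)\ne0\}$.*

*Proof.* By Theorem 4.1, for $x$ in a dense open subset, the temperature of $\Sigma'$ has nonzero gradient at $x$ at some time $t$. Near $x$, the level sets $\{u_j(t,\cdot)=c(t)\}$ are then connected analytic graphs converging smoothly to $\Sigma'$. For large $j$, the set $\Sigma_j$ meets this neighborhood and is contained there in the graph. By (P1) and (P2) it equals the graph. $\square$

## 5. The mirror condition

### 5.1. Statement

Let $W\subset\Sigma_{\rm reg}$ be open, with unit normal $N$. Let $\phi>0$ be a smooth function on $W$ with $|\bar\nabla\phi|<1$, and put
$$\theta=\sqrt{1-|\bar\nabla\phi|^2},\qquad \omega_\pm=\bar\nabla\phi\pm\theta N,\qquad y_\pm(x)=x-\phi(x)\,\omega_\pm(x).$$
The points $y_\pm(x)$ are mirror images in the tangent hyperplane at $x$.

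Near $W$, let $\phi_\pm$ solve $|\nabla\phi_\pm|=1$, with $\phi_\pm=\phi$ and $\nabla\phi_\pm=\omega_\pm$ on $W$. Set
$$A_\pm=\nabla^2\phi_\pm,\qquad D_\pm=\det(I-\phi A_\pm).$$
The intrinsic Hessian of $\phi$ equals $A_\pm\pm\theta S$ on $TW$. Therefore
$$A_\pm\omega_\pm=0,\qquad A_--A_+=2\theta S\quad\text{as quadratic forms on }TW. \tag{5.1}$$

Dropping the signs, we have $dy=(I-\phi A)\Pi$, where $\Pi:TW\to\omega^\perp$ is the orthogonal projection, an isomorphism. So $\omega$ is orthogonal to the image of $dy$, and $y$ is an immersion exactly where $D\ne0$. There the shape operator of its image, with respect to $\omega$, is
$$S_y=-A(I-\phi A)^{-1}\quad\text{on }\omega^\perp. \tag{5.2}$$

If $y_\pm$ immerses a neighborhood of $x$ into $\Sigma$, let $\alpha_\pm(x)=i^{-\iota}$, where $\iota$ is the number of negative eigenvalues of $I-\phi A_\pm$. Otherwise let $\alpha_\pm(x)=0$. Define
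$$\mathcal M=\alpha_+|D_+|^{1/2}+\alpha_-|D_-|^{1/2}.$$

**Theorem C** (mirror condition). *On a dense open set $W'\subset W$, the point $y_\pm(x)$ is regular whenever $\alpha_\pm(x)\ne0$, and the following hold.*

(a) *If $\bar\nabla\phi$ vanishes nowhere, then $\mathcal M=0$.*

(b) *If $\phi$ is a constant $r$, then $\mathcal M$ is a constant depending only on $f$ and $r$.*

### 5.2. Proof of Theorem C

Let $W'$ be the set of points near which each of the two maps $y_\pm$ is of one of three types:

- (i) its image misses $\Sigma$;
- (ii) it is a diffeomorphism onto an open subset of $\Sigma_{\rm reg}$;
- (iii) it has constant rank $j<n$.

The set $W'$ is open and dense, because $\Sigma$ is closed and its singular set is $\mathcal H^n$-null.

Choose $\beta\in C_c^\infty(1,2)$ with $\int s^{-n/2}\beta(s)\,ds=1$, and let $g(\tau)=\int e^{is\tau}\beta(s)\,ds$, a Schwartz function. For a smooth $\chi$ supported close to a point $x_0\in W'$, consider
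$$I(\lambda)=\int_W\chi(x)\int g\big(\lambda\Psi(x,z)\big)\,d\mu(z)\,dx,\qquad\Psi(x,z)=|x-z|-\phi(x).$$
We claim that
$$\lim_{\lambda\to\infty}\lambda^{n/2}I(\lambda)=(2\pi)^{n/2}e^{i\pi n/4}\int_W\chi\,\phi^{n/2}\mathcal M\,dx. \tag{5.3}$$

The theorem follows from (5.3). Indeed, uniform distribution gives
$$I(\lambda)=\int_0^\infty\int_W\chi(x)\,g\big(\lambda(r-\phi(x))\big)\,dx\,df(r).$$
In case (a), the inner integral is $O(\lambda^{-K}(1+r)^{-K})$ for every $K$. For bounded $r$ this follows by integrating by parts in $x$, and for large $r$ from the decay of $g$. So the limit in (5.3) is zero. In case (b), $I(\lambda)$ is $\int\chi$ times a quantity depending only on $f$, $r$ and $\lambda$. Since $\chi$ is arbitrary and $\mathcal M$ is continuous on $W'$, both assertions follow.

It remains to prove (5.3).

**Localization.** A region where $|\Psi|$ is bounded below contributes $O(\lambda^{-\infty})$, by (P1) and the decay of $g$. On the rest, $z$ is bounded and stays away from $x$, and we regard $s\Psi$ as a phase in the variables $(x,s)$. Its gradient $(s\bar\nabla_x\Psi,\Psi)$ vanishes only for $z=y_\pm(x)$.

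Since $\theta\ne0$, the map $z\mapsto(\bar\nabla_x\Psi,\Psi)$ is a local diffeomorphism at these two points. Near each of them,
$$|\bar\nabla_x\Psi|+|\Psi|\ge C^{-1}|z-y_\pm(x)|. \tag{5.4}$$
Integrating by parts, we may therefore cut off $z$ to small neighborhoods of $y_+(x_0)$ and $y_-(x_0)$. We treat one of them and drop the sign. Type (i) contributes nothing.

**Type (ii).** For fixed $x$, the function $\Psi(x,\cdot)|_\Sigma$ has a critical point at $y(x)$, with value $0$. By (5.2) its Hessian there is
$$\phi^{-1}I-S_y=\phi^{-1}(I-\phi A)^{-1}.$$
This is nondegenerate, so there is no other critical point in a small neighborhood. By stationary phase [Hö, Theorem 7.7.5], the integral of $e^{is\lambda\Psi}$ in $z$ is
$$\Big(\frac{2\pi\phi}{s\lambda}\Big)^{n/2}e^{i\pi n/4}\,\alpha\,|D|^{1/2}+O(\lambda^{-n/2-1}).$$
Integrating in $s$ and $x$ gives the corresponding term of (5.3).

**Type (iii).** We must show that the contribution is $o(\lambda^{-n/2})$. Here $y(x)$ may be a singular point of $\Sigma$, so we use only (P1).

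Locally the image of $y$ is a $j$-dimensional submanifold $Y$. The map $x\mapsto(y,\omega)$ is an immersion, since $dy+\phi\,d\omega=\Pi$. It is thus a local diffeomorphism into the unit normal bundle of $Y$.

Let $\delta=\lambda^{-1/2+\varepsilon}$, with $\varepsilon>0$ small, and insert a smooth cutoff in $(z-y(x))/\delta$. Where $|z-y|\ge\delta$, estimate (5.4) shows that each integration by parts in $(x,s)$ gains a factor $(\lambda\delta^2)^{-1}=\lambda^{-2\varepsilon}$ [Hö, Theorem 7.7.1]. This part is $O(\lambda^{-\infty})$.

Where $|z-y|\le2\delta$, we have $\Psi=-\langle\omega,z-y\rangle+O(\delta^2)$. Moreover $g(\lambda\Psi)=O(\lambda^{-\infty})$ unless $|\Psi|\le\delta^2$. So it suffices to bound the measure of
$$\{(y,\omega,z):\ |z-y|\le2\delta,\ |\langle\omega,z-y\rangle|\le C\delta^2\}.$$
Fix $y$, and divide the points $z$ into two groups.

- Those within $\delta^{3/2}$ of $y+T_yY$ are covered by $C\delta^{-j/2}$ balls of radius $\delta^{3/2}$. Their mass is at most $C\delta^{(3n-j)/2}\le C\delta^{n+1/2}$.
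- The others have mass at most $C\delta^n$. For each of them, $\omega$ is confined to an equatorial band of width $C\delta^{1/2}$ in the normal sphere $\mathbb S^{n-j}$, where $n-j\geq1$.

The total is $O(\delta^{n+1/2})$, which is $o(\lambda^{-n/2})$ for small $\varepsilon$. This proves (5.3). $\square$

## 6. Rigidity of the mirror condition

Throughout this section we assume that every member of $\mathcal C_f$ is relatively dense.

### 6.1. Oblique segments: a flat model

**Theorem 6.1.** *The class $\mathcal C_f$ contains a union of parallel hyperplanes.*

*Proof.* For $\Sigma\in\mathcal C_f$, let $k(\Sigma)$ be the largest rank of $S$ on $\Sigma_{\rm reg}$. Let $E(\Sigma)$ be the linear span of the normals at the points where this rank is attained. Choose $\Sigma$ with the least $k=k(\Sigma)$ and, subject to this, the least $\dim E(\Sigma)$.

If $k=0$, then by (P1)–(P3) $\Sigma$ is a locally finite union of parallel hyperplanes. Suppose that $k\ge1$.

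**Step 1: a nearly plane front.** By (G1), a piece of $\Sigma$ of rank $k$ has a parametrization
$$F(p,q)=\gamma(p)+\sum_iq_i\xi_i(p),\qquad p\in\mathbb R^k,\ q\in\mathbb R^{n-k}\ \text{small},$$
whose unit normal $\nu(p)$ depends only on $p$ and is an immersion. By (P2), $F(p,q)\in\Sigma$ for *all* $q\in\mathbb R^{n-k}$. The Gram determinant of $F$ is a nonzero polynomial in $q$, so $F$ is an immersion on a dense open set.

With $\sigma=\langle\gamma,\nu\rangle$, the plane $F(p,\mathbb R^{n-k})$ has equations
$$\langle y,\nu(p)\rangle=\sigma(p),\qquad\langle y,d\nu(p)\rangle=d\sigma(p). \tag{6.1}$$

Let $e=\nu(0)\in E(\Sigma)$. The function $\langle e,\nu(p)\rangle$ has a nondegenerate maximum at $p=0$. Fix $R$, and let $z\in B_R(Te)$ with $T$ large. By the implicit function theorem,
$$p\mapsto\langle z,\nu(p)\rangle-\sigma(p)$$
has a critical point $p(z)$ near $0$ which depends smoothly on $(z/T,1/T)$. Its critical value $\phi(z)$ satisfies
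$$\phi=T+O(1),\qquad\nabla\phi=\nu(p(z))=e+O(1/T),\qquad\nabla^2\phi=O(1/T). \tag{6.2}$$

The point $z-\phi\nabla\phi$ satisfies (6.1), so it equals $F(p(z),q(z))$ for a smooth $q(z)$, and lies in $\Sigma$. The map $z\mapsto(p,q,\phi)$ has the smooth left inverse $F+\phi\nu$, so it is a local diffeomorphism. Hence $(p,q)$ are local coordinates on any hypersurface transversal to $\nabla\phi$. On a dense open subset of such a hypersurface, $z\mapsto z-\phi\nabla\phi$ is therefore an immersion into $\Sigma$.

**Step 2: the limit along the normal.** By relative density and Lemma 2.2, $\Sigma-T_je\to\Sigma'\in\mathcal C_f$ for some $T_j\to\infty$. Corollary 4.2 gives $k(\Sigma')\le k$, so equality holds by our choice of $\Sigma$. The same corollary then gives $E(\Sigma')\subset E(\Sigma)$. We shall show that $E(\Sigma')\perp e$, which contradicts the minimality of $\dim E(\Sigma)$.

Suppose not. Then there is $x\in\Sigma'_{\rm reg}$ with $\operatorname{rank}S(x)=k$ and, for a suitable orientation, $\langle e,N(x)\rangle>0$. Moving $x$ slightly, we may assume that $\langle e,N(x)\rangle<1$ and that the convergence is smooth near $x$.

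Let $W_j\subset\Sigma$ be the corresponding piece near $T_je+x$. Apply Theorem C(a) to the restriction to $W_j$ of the function $\phi$ from Step 1, so that $\phi_+=\phi$. By Step 1, $\alpha_+\ne0$ on a dense open subset of $W_j$. Choose $x_j$ in this subset and in $W_j'$, with $x_j-T_je\to x$.

At $x_j$, the equation $\mathcal M=0$ gives $\alpha_-\ne0$ and $|D_-|=|D_+|$. By (5.2) and (6.2) it follows that
$$\operatorname{rank}A_-\le k,\qquad|D_-|=|D_+|=O(1).$$

On the other hand, $A_+\to0$. By (5.1), $A_-$ converges to a symmetric matrix with the same rank as $S(x)$, namely $k$. So for large $j$ the matrix $A_-$ has exactly $k$ nonzero eigenvalues, all bounded away from zero. Then
$$|D_-|=|\det(I-\phi A_-)|\ge C^{-1}T_j^{\,k}\to\infty,$$
a contradiction. $\square$

After a rotation, the flat model is $X\times\mathbb R^n$, with $X\subset\mathbb R$ discrete and relatively dense. For each $s_0\in X$,
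$$f(r)=\omega_n\sum_{s\in X}\big(r^2-(s-s_0)^2\big)_+^{n/2}.$$
Thus $f$ determines the distances $|s-s_0|$ with their multiplicities, and these do not depend on $s_0$. It follows, as in [KiP], that
$$X\text{ is similar to }\{0,b\}+\mathbb Z\text{ for some }0\le b<\tfrac12. \tag{6.3}$$
Indeed, let $d$ be the least positive distance. If it has multiplicity two, $X$ is an arithmetic progression. Otherwise $X$ consists of pairs of points at distance $d$, separated by gaps $g_i>d$. Comparing the second distance at the two points of a pair gives $\min(g_i,d+g_{i-1})=\min(g_{i-1},d+g_i)$, so $g_i=g_{i-1}$.

### 6.2. Orthogonal segments: the concentric spheres

**Theorem 6.2.** *If $\Sigma\in\mathcal C_f$ has a regular point with $S\ne0$, then $\Sigma$ is similar to one of the sets (4).*

*Proof.* Let $r_1<r_2<\cdots$ be the positive distances in $X$ from one of its points, and let $m_j\in\{1,2\}$ be their multiplicities. For $\phi\equiv r_j$ we have $y_\pm=x\mp r_jN$ and $A_\pm=\mp S$, and on the flat model $\mathcal M=m_j$. Write $P(r)=\det(I+rS(x))$. By Theorem C(b),
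$$\alpha_+|P(r_j)|^{1/2}+\alpha_-|P(-r_j)|^{1/2}=m_j. \tag{6.4}$$
By Baire's theorem, this holds for all $j$ on a dense subset of $\Sigma_{\rm reg}$. We call its points *generic*.

**Step 1: the principal curvatures.** Let $x$ be generic, with $S(x)\ne0$. Both square roots in (6.4) tend to infinity with $j$, and their ratio tends to $1$. Since $\alpha_\pm\in\{0,\pm1,\pm i\}$, we get $\alpha_+=-\alpha_-=\pm1$ for large $j$. In particular:

$(*)$ *For all large $j$, both parallel hypersurfaces at distance $r_j$ from a small neighborhood of $x$ lie in $\Sigma$.*

Let $m\in\{\pm1,\pm2\}$ be a value taken infinitely often by $|P(r_j)|^{1/2}-|P(-r_j)|^{1/2}$. At the corresponding $r=r_j$,
$$2m\,|P(r)|^{1/2}=|P(r)|-|P(-r)|+m^2.$$
For large $r$ the right side is a polynomial. Hence $\pm P$ is the square of a real polynomial. As $P(0)=1$, we can write $P=h^2$, where
$$h(r)=\prod_{i=1}^l(1+r\kappa_i),\qquad l\ge1,\quad\kappa_i\ne0.$$
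Then $h(r)-(-1)^lh(-r)=\pm m$ identically. Setting $r=0$ shows that $l$ is odd and $|m|=2$, so
$$h(r)+h(-r)=2. \tag{6.5}$$

We draw two conclusions. First, $m_j=2$ for all large $j$. By (6.3), after scaling, $X$ is a translate of $\mathbb Z$. So $r_j=j$ and $m_j=2$ for every $j$.

Second, apply $(*)$ at a generic point of maximal rank. The principal curvatures of a parallel hypersurface are $\kappa/(1-j\kappa)$. For large $j$ we obtain an open set $W\subset\Sigma_{\rm reg}$ of constant positive rank, on which all nonzero principal curvatures have the same sign. At its generic points, (6.5) says that $\sum_{i<i'}\kappa_i\kappa_{i'}=0$, and this forces $l=1$. By continuity, the principal curvatures on $W$ are $\kappa,\kappa,0,\dots,0$, with $\kappa\ne0$.

**Step 2: $W$ is cylindrical.** By (G2), in suitable coordinates $(v,z)\in\mathbb R^3\times\mathbb R^{n-2}$, the set $W$ contains a piece of the sphere $\{|v|=a,\ z=0\}$. The normals along this piece pass through a point equidistant from it, say $(0,w)$.

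By (G1), the flat leaf through $(v,0)$ is orthogonal to this sphere and to $(v,-w)$. It is therefore part of
$$\{(\tau v,z):(\tau-1)a^2=\langle w,z\rangle\}.$$
By (P2), $\Sigma$ contains the whole set
$$a|v|=|\ell(z)|,\qquad\ell(z)=a^2+\langle w,z\rangle.$$

Suppose that $w\ne0$, so that this set is a double cone. By $(*)$ and (P2), $\Sigma$ also contains a parallel double cone $a|v|=|\ell(z)+\ell_0|$ with $\ell_0\ne0$. The two cones cross transversally where $\ell=-\ell_0/2$, contrary to (P3). So $w=0$, and $\Sigma$ contains the cylinder $|v|=a$.

**Step 3: the radii.** Let $\mathcal R$ be the set of $R>0$ such that the cylinder $|v|=R$ lies in $\Sigma$. By $(*)$ and (P2), $j\pm a\in\mathcal R$ for all large $j$.

If $R\in\mathcal R$ and $R>1$, then (6.4) with $j=1$, at a generic point of that cylinder, reads
$$\alpha_{\rm out}(1+1/R)+\alpha_{\rm in}(1-1/R)=2.$$
Since $1+1/R<2$, we must have $\alpha_{\rm in}\ne0$, and hence $R-1\in\mathcal R$. So $\mathcal R$ contains every positive element of $\pm a+\mathbb Z$.

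If $2a\notin\mathbb Z$, these cylinders have area $(2+o(1))|B_r|$ in a large ball $B_r$. This is impossible, because $f(r)=(1+o(1))|B_r|$. So $2a\in\mathbb Z$, and $\Sigma$ contains one of the sets (4). By Section 3, that closed subset already has the function $f$. Its complement in $\Sigma$ is thus relatively open and $\mu$-null, hence empty. $\square$

## 7. End of proof

Sufficiency was shown in Section 3. For necessity we follow the two alternatives of Theorem B.

Suppose that all members of $\mathcal C_f$ are relatively dense. If $S\equiv0$ on $\Sigma_{\rm reg}$, then $\Sigma$ is a union of parallel hyperplanes, and (6.3) gives (1). Otherwise Theorem 6.2 gives (4).

Suppose now that $\Sigma\subset\{Q=0\}$ with $\deg Q\le2$. If $Q$ has a real linear factor, then by (P1)–(P3) $\Sigma$ is one hyperplane or two parallel ones, as in (1). Otherwise, by (P2), $\Sigma$ contains a component of the nonsingular part of the quadric. There are two cases.

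- **The quadric is $\mathcal E\times\mathbb R^{n-k}$, with $\mathcal E$ an ellipsoid of dimension $k\geq1$.** Then $\Sigma$ is the whole quadric. By (1.1), $\int_{\mathcal E}e^{-s|x-z|^2}dz$ does not depend on $x\in\mathcal E$. Differentiating at $s=0$, neither does $\int_{\mathcal E}|x-z|^2dz$. So $\mathcal E$ is a sphere about its barycenter, as in [Ch], and we obtain (2).

- **The quadric is a hyperboloid, a paraboloid or a cone, times a Euclidean factor.** Then $|\nabla Q|$ is unbounded on each component of the nonsingular part. Choose $x_j\in\Sigma$ with $|\nabla Q(x_j)|\to\infty$. Along a subsequence, $Q(x_j+\cdot)/|\nabla Q(x_j)|$ tends to a nonzero linear function. By Lemma 2.2 and (P2), $\mathcal C_f$ contains a hyperplane. Hence $f(r)=\omega_nr^n$, and Theorem 1.2 applies.

This proves Theorem A. $\square$

## Appendix A. Proof of Theorem B

We first show that $\Sigma$ lies in a quadric in each of the following cases:

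(a) $f(r)=O(r^n)$ as $r\to\infty$;

(b) $\Sigma$ lies in a half-space.

Assume that $0\in\Sigma$, and put $Z(\varepsilon)=\int e^{-\varepsilon^2|z|^2/2}d\mu$. Let $Y=\varepsilon z$, where $z$ has the probability law $Z^{-1}e^{-\varepsilon^2|z|^2/2}\mu$. From $Z\ge e^{-1/2}f(1/\varepsilon)$ and (2.1), we see that $\mathbb E\,e^{|Y|}$ is bounded uniformly in $\varepsilon$.

For $x\in\Sigma$, condition (1.1) says that $\mathbb E\,e^{\varepsilon\langle x,Y\rangle}=e^{\varepsilon^2|x|^2/2}$. Expanding as $\varepsilon\to0$,
$$\frac2\varepsilon\,\mathbb E\langle x,Y\rangle+\mathbb E\langle x,Y\rangle^2-|x|^2\longrightarrow0 .$$
If no quadric contains $\Sigma$, a quadratic polynomial is determined by its values at finitely many points of $\Sigma$. The coefficients above then tend to zero, so
$$\mathbb EY\to0,\qquad\mathbb E(Y\otimes Y)\to I.$$

In case (a), we get $-\varepsilon Z'/Z=\mathbb E|Y|^2\to n+1$. Thus $Z=\varepsilon^{-(n+1)+o(1)}$, whereas (a) gives $Z=O(\varepsilon^{-n})$.

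In case (b), some coordinate satisfies $Y_1\ge-C\varepsilon$, so $\mathbb E|Y_1|\to0$. The third moments are bounded, hence $\mathbb EY_1^2\to0$. This is again a contradiction.

Now, if $f(r)=O(r^n)$, case (a) gives the first alternative of the theorem. Otherwise no member of $\mathcal C_f$ lies in a quadric, since quadrics have area growth $O(r^n)$ by Crofton's formula. Suppose that some $\Sigma\in\mathcal C_f$ is not relatively dense. Then there are open balls with radii tending to infinity, disjoint from $\Sigma$ and touching it at points $z_j$. A limit of $\Sigma-z_j$ is a member of $\mathcal C_f$ lying in a half-space, and so in a quadric by (b). This is impossible. $\square$

## Appendix B. Proof of Lemma 2.3

In normal coordinates, $\Delta=-\partial_\rho^2+\eta\,\partial_\rho+\bar\Delta$. For $U=e^{-\lambda\rho+w}$ we find
$$(\Delta+\lambda^2)U=\big(2\lambda w'-\lambda\eta-w''-(w')^2+\eta w'+\bar\Delta w-|\bar\nabla w|^2\big)U.$$
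Take $w=\sum_{k\le K}\lambda^{-k}w_k$. By (2.2) the right side is $O(\lambda^{-K})$, and $U=1$ on $W$.

Fix $x_0\in W$ and a small $\delta\le\frac14$. For large $\lambda$, the function $e^{\lambda(|x-x_0|^2-\delta^2)}$ is a supersolution of $\Delta+\lambda^2$ in $B_\delta(x_0)$. On the given side of $W$, the maximum principle yields
$$|V_\lambda-U|\le C\lambda^{-K}+Ce^{\lambda(|x-x_0|^2-\delta^2)}.$$
Thus, on that side of $B_{\delta/2}(x_0)$, both $V_\lambda-U$ and its Laplacian are $O(\lambda^{2-K})$. Since $V_\lambda-U$ vanishes on $W$, the boundary gradient estimate gives $\partial_N(V_\lambda-U)(x_0)=O(\lambda^{2-K})$. As $K$ is arbitrary, the expansion follows. $\square$
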